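\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\swapnumbers
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newcommand{\rem}{\smallskip\noindent\textit{Remark: }}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\D}{\mathcal D}
\newcommand{\Lc}{\mathcal L}
\newcommand{\s}{\mathbf s}

\title{The vanishing cycles of a Shimura variety are seldom free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute, with $\Z_l$-coefficients, the vanishing cycles of level $\Gamma(p)$ at every point of a Shimura variety of abelian type with good reduction at $p>2$. We also compute the cohomology of the level $p$ deformation space of an arbitrary $p$-divisible group. In both cases the answer is the cohomology of a parabolic Deligne--Lusztig variety which depends only on the Ekedahl--Oort stratum. A class of degree $3$ then shows that Boyer's freeness theorem for Lubin--Tate spaces fails, at every level $p^m$, for Shimura varieties which are not fully Hodge--Newton decomposable. For this we assume the derived group simply connected and leave aside two small unitary types. For a $p$-divisible group, the cohomology is free at level $p$ if the $a$-number is at most $1$, and contains $\Z_l/(p^2-1)$ if the $a$-number is at least $3$.
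\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Boy}, Boyer proves that the $\Z_l$-cohomology of the Lubin--Tate tower has no torsion. Equivalently, the stalks of the vanishing cycles of a Shimura variety of Kottwitz--Harris--Taylor type are free at every level. What are these stalks for other Shimura varieties, and are they still free?

Boyer's method relies on two features of one-dimensional $p$-divisible groups: Drinfeld level structures give regular models, and the group is geometrically constant along each Newton stratum. Both are lost in general. We use no integral model of positive level, and start instead from the following observation.

\medskip
\noindent\textbf{Fact 1.} \textit{After a pro-$p$ covering, the level $p$ deformation space tilts to the locus $g^{-1}F(g)=\mu(z)\,u\,\dot w$. This equation is quasi-homogeneous, with positive weights in $z$ and in all the coordinates of $u$.}
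\medskip

So, as for the Milnor fibre of a quasi-homogeneous singularity, the local space should have the cohomology of the affine variety $z=1$, which is essentially a Deligne--Lusztig variety. There are two difficulties: the covering is wildly ramified at infinity, and one must descend from the pro-$p$ covering. Overcoming them gives Theorem \ref{th-A}, which describes all the stalks at level $p$ as integral representations of the finite reductive group. In the Hodge type case it also gives the action of inertia.

The question of torsion is thereby transferred to Deligne--Lusztig varieties.

\medskip
\noindent\textbf{Fact 2.} \textit{For a simple simply connected group $G$ over $\F_q$, the generator of $H^3(G,\Z_l)$ defines a torsion class on every Deligne--Lusztig variety. If $G$ is split and $l$ divides $q^2-1$, this class is non-zero as soon as a long simple reflection occurs three times in the defining word.}
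\medskip

Lubin--Tate space corresponds to a Coxeter element, in which no letter is repeated. In general we obtain the following results, stated precisely in \S\ref{ss-state}.
\begin{itemize}
\item The deformation space of a $p$-divisible group of $a$-number $\le1$ has free cohomology at level $p$. If the $a$-number is $\ge3$, then $H^3$ contains $\Z_l/(p^2-1)$ at every level $p^m$, $m\ge1$.
\item If the datum is not fully Hodge--Newton decomposable in the sense of \cite{GHN}, the vanishing cycles have torsion at every such level. Here the derived group is simply connected and the types ${}^2A_2$ and ${}^2A_4$ are left aside. This applies to Siegel varieties of genus $\ge3$, and to Hilbert modular varieties of dimension $\ge3$ at an inert prime. Among the latter, every power of every $l\ne p$ occurs as the order of a class.
\end{itemize}

We do not prove the converse of the second statement: freeness in the other fully Hodge--Newton decomposable cases is not decided here. Our freeness results concern only level $p$, and one family of groups of $a$-number $2$ remains undecided.

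The paper is organized as follows. Section 1 recalls the geometry and states the theorems. Section 2 computes the vanishing cycles, and Section 3 studies the torsion class. Standard facts on groups are collected in the appendix.

Let us finally mention the closest earlier work. For Lubin--Tate space, Theorem \ref{th-A} is due to Yoshida \cite{Yos} in the Grothendieck group, and to Dat \cite{Dat} with integral coefficients. For a general group, and a basic point with a representative of length zero, Takaya \cite{Tak} constructed a special affinoid of the kind used in \S\ref{ss-proofA}. He identified its reduction with a parabolic Deligne--Lusztig variety and deduced that certain regular supercuspidal representations occur in middle degree; see \cite{Tak2} for positive depth. What is new in Theorem \ref{th-A} is that all points are treated and that the affinoid carries the whole cohomology. Torsion in non-Coxeter Deligne--Lusztig varieties was expected by Dudas \cite{Dud}. Our class is suggested by Quillen's computation \cite{Qui} of $K_3(\F_q)=\Z/(q^2-1)$.

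\section{Geometric reminders}

Throughout, $l\neq p$ are primes and $k=\overline\F_p$. We put $\breve\Z_p=W(k)$, and $C$ is a completed algebraic closure of $\breve\Q_p$. The absolute Galois group of $\breve\Q_p$ is denoted $I$. The ring $\Lambda$ is $\Z/l^n$ or $\Z_l$; cohomology with $\Z_l$-coefficients is defined by inverse limit. Tate twists are omitted. We fix $p^\flat=(p,p^{1/p},\dots)\in C^\flat$.

\subsection{Deformation towers}

Let $\mathcal G$ be a reductive group over $\Z_p$ with a Borel pair. Let $G=\mathcal G_k$, with Frobenius endomorphism $F$, $F$-stable Borel subgroup $B=TN$ and Weyl group $W$. Fix an antidominant minuscule cocharacter $\mu_0$.

For $\mu\in W\mu_0$, let $M$ be its centralizer. Let $U$ (resp.\ $U^+$) be generated by the root subgroups with $\langle\alpha,\mu\rangle=-1$ (resp.\ $+1$). The group $U$ is a vector group, with coordinates $u(t)=\prod_\alpha u_\alpha(t_\alpha)$.

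By a \emph{point} $x$ we mean a $\mathcal G$-torsor over $\breve\Z_p$ with a Frobenius whose matrix, in some trivialization, is $\mu(p)X$ with $X\in\mathcal G(\breve\Z_p)$. Ito \cite[\S4]{Ito} constructs its universal deformation over $R_x=\breve\Z_p[[t_\alpha]]$. It is a prismatic $F$-crystal with $\mathcal G$-structure. On the prism $(\breve\Z_p[[v,t_\alpha]],(p-v))$, where $\varphi(v)=v^p$ and $\varphi(t_\alpha)=t_\alpha^p$, its value is the trivial torsor with Frobenius
\[
\mu(p-v)\,u(t)\,X .
\]

\begin{defi}
Let $\D_{x,0}$ be the generic fibre of $\operatorname{Spf}R_x$ over $C$, an open unit polydisc. For $m\ge1$, let $\D_{x,m}\to\D_{x,0}$ be the $\mathcal G(\Z/p^m)$-torsor given by the \'etale realization of the universal deformation.
\end{defi}

We use the \'etale realization only through its definition modulo $p$, cf.\ \cite[\S1.2]{Tak}. Take an affinoid perfectoid space over $\D_{x,0}$ with compatible $p$-power roots $t_\alpha^\flat$ of the $t_\alpha$. The pullback of $\D_{x,1}$ to this space tilts, functorially, to the $G^F$-torsor
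\begin{equation}\label{eq-lang}
\{g\in G:\ g^{-1}F(g)=\mu(z)\,u(t^\flat)\,\bar X\},\qquad z=-p^\flat,\quad \bar X=X\bmod p .
\end{equation}

These towers arise in the following two situations.
\begin{itemize}
\item[(BT)] Let $H$ be a $p$-divisible group over $k$ of dimension $d$ and height $h=c+d$. Take $\mathcal G=GL_h$ and $\mu_0=(0^c,1^d)$, and let $x$ be the Dieudonn\'e module. Then $R_x$ is the universal deformation ring of $H$ \cite[Theorem 6.2.1]{Ito}, and the \'etale realization is the dual Tate module \cite{ALB,DLMS}. So $\D_{H,m}:=\D_{x,m}$ is the deformation space of $H$ with level $p^m$ structure.
\item[(Sh)] Let $p>2$, and let $\mathscr S$ be the integral canonical model of a Shimura variety of abelian type and level $\mathcal G(\Z_p)K^p$, with $K^p$ neat. We assume $\mathcal G=\mathcal G^c$ in the notation of \cite{IKY}, as is automatic for Hodge type. By \cite{IKY}, a $k$-point of $\mathscr S$ defines a point $x$ whose ring $R_x$ is the completed strict henselization. Moreover $\D_{x,m}$ is the preimage of the corresponding tube in the Shimura variety of level $\Gamma(p^m)$.
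\end{itemize}

In case (Sh), let $\mathscr S_m$ be the normalization of $\mathscr S$ in level $\Gamma(p^m)$. Berkovich's comparison theorem \cite{Ber} gives
\[
H^i(\D_{x,m},\Lambda)=\bigoplus_{y\in\mathscr S_m(k),\ y\mapsto x}(R^i\Psi\Lambda)_y .
\]

\rem the covering $\D_{x,m}\to\D_{x,1}$ is a torsor under a $p$-group. Hence $H^i(\D_{x,1},\Lambda)$ is a direct summand of $H^i(\D_{x,m},\Lambda)$.

\subsection{Ekedahl--Oort types and Deligne--Lusztig varieties}

A change of trivialization replaces $\bar X$ by $u_+^{-1}m^{-1}\bar XF(m)F(u)$, with $u_+\in U^+$, $m\in M$ and $u\in U$ arbitrary. The classes so defined are the orbits of an algebraic zip datum, and each of them meets the normalizer of $T$ \cite[Theorem 7.5]{PWZ}. We may therefore assume that $\bar X=\dot w$ lifts an element $w\in W$.

\begin{nota}\label{nota-lambda}
Put $F'=\operatorname{ad}(\dot w)\circ F$. It acts on $X_*(T)$ as $p\theta$, with $\theta$ of finite order. For the contragredient action of $\theta$ on roots, $F'$ maps the root subgroup of $\alpha$ onto that of $\theta\alpha$. Choose $r\ge1$ with $\theta^r\mu=\mu$, and set
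\[
e=p^r-1,\qquad \lambda=\sum_{i=0}^{r-1}p^i\theta^i\mu,\qquad\text{so that}\quad F'\lambda=\lambda+e\mu .
\]
Let $L$ be the centralizer of $\lambda$, and let $V$ be generated by the root subgroups with $\langle\alpha,\lambda\rangle<0$. For a root $\alpha$ of $U$, put $m_\alpha=-\langle\alpha,F'\lambda\rangle$.
\end{nota}

\begin{lemm}\label{lem-weights}
The group $L$ is $F'$-stable and contained in $M$. All the $m_\alpha$ are positive, and $F'(V)=U\rtimes(M\cap V)$.
\end{lemm}

\begin{proof}
We have $\langle\alpha,\lambda\rangle=\sum_{j=1}^{r}p^{r-j}\langle\theta^j\alpha,\mu\rangle$, with coefficients in $\{0,\pm1\}$. So $\langle\alpha,\lambda\rangle$ has the sign of the first non-zero term of the sequence $(\langle\theta^j\alpha,\mu\rangle)_{j\ge1}$, and vanishes only if all its terms do. Thus $L$ is the common centralizer of the $\theta^i\mu$, which gives the first claim.

If $\langle\alpha,\mu\rangle=-1$, the same formula gives $\langle\alpha,\lambda\rangle<e$. Hence $m_\alpha=e-\langle\alpha,\lambda\rangle>0$. Finally, the roots of $F'(V)$ are those with $\langle\alpha,\lambda+e\mu\rangle<0$. By what precedes, these are the roots of $U$ and those of $M\cap V$.
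\end{proof}

Let $W^{\mu_0}$ be the set of $w\in W$ of minimal length in $w\operatorname{Stab}_W(\mu_0)$.

\begin{lemm}\label{lem-type}
For every $x$, one can choose $\mu$ and $\dot w$ such that $w\in W^{\mu_0}$ and $\mu=w\mu_0$. For any such pair, $V\subset B$ and $B\cap L$ is $F'$-stable.
\end{lemm}

\begin{proof}
The conditions $w\in W^{\mu_0}$ and $\mu=w\mu_0$ together amount to
\begin{equation}\label{eq-borel}
F'(B)=U\cdot(M\cap B).
\end{equation}
By Lang's theorem for $(L,F')$, we may multiply $\dot w$ on the left by any element of the normalizer of $T$ in $L$. This does not change $\lambda$, and lets us assume that $F'$ stabilizes a Borel subgroup $B_L\supset T$ of $L$. Next replace $(\mu,\dot w)$ by $(n^{-1}\mu n,\ n^{-1}\dot wF(n))$, for a suitable $n$ normalizing $T$, so that $B_LV=B$. Then \eqref{eq-borel} follows from Lemma \ref{lem-weights}.

Conversely, assume \eqref{eq-borel}, and let $\alpha$ be a root of $V$. We show that $\alpha$ is positive by induction on the least $j\ge1$ with $\langle\theta^j\alpha,\mu\rangle\ne0$. If $j=1$, then $\theta\alpha$ is a root of $U$. Otherwise $\theta\alpha$ is a root of $M\cap V$, and is positive by induction. In both cases $\theta\alpha$ is a root of $F'(B)$, so $\alpha$ is positive. Lastly, $F'(B\cap L)=F'(B)\cap L=B\cap L$.
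\end{proof}

\begin{defi}
We then say that $x$ has \emph{type} $w$, and we set
\[
Y_w=\{gV\in G/V:\ g^{-1}F(g)\in V\dot wF(V)\},\qquad Z_w=\{g\in G:\ g^{-1}F(g)\in U\dot w\}.
\]
On both varieties, $G^F$ acts on the left and $L^{F'}$ on the right.
\end{defi}

\rem $Y_w$ is the Deligne--Lusztig variety which defines Lusztig induction from $L^{F'}$ to $G^F$. In the special fibre, the points of type $w$ form an Ekedahl--Oort stratum, of codimension the length $\ell(w)$, cf.\ \cite{PWZ}. In case (Sh), all these strata are non-empty \cite{MY}.

\begin{lemm}\label{lem-ZY}
The natural map $Z_w\to Y_w$ induces an isomorphism on cohomology.
\end{lemm}

\begin{proof}
The variety $\widetilde Y=\{g:\ g^{-1}F(g)\in F'(V)\dot w\}$ is a torsor over $Y_w$ under the connected unipotent group $V\cap F'(V)$. So it suffices to see that multiplication $Z_w\times(M\cap V)\to\widetilde Y$ is an isomorphism. This holds provided that
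\[
(M\cap V)\times U\to F'(V),\qquad (y,u)\mapsto y^{-1}uF'(y)
\]
is an isomorphism. Let $\phi$ be the endomorphism of $M\cap V$ given by $F'$ followed by reduction modulo $U$. Modulo $U$, our map is $y\mapsto y^{-1}\phi(y)$. For fixed $y$, it identifies $U$ with a coset of $U$. No root of $V$ is a root of $L$, so $\phi^r$ is trivial. Hence $y\mapsto y^{-1}\phi(y)$ has the inverse $y'\mapsto(y'\phi(y')\cdots\phi^{r-1}(y'))^{-1}$.
\end{proof}

\subsection{Statements}\label{ss-state}

For $\gamma\in I$, let $\zeta(\gamma)\in k^\times$ be the reduction of $\gamma(p^{1/e})/p^{1/e}$. Since $F'\lambda=\lambda+e\mu$, the element $\lambda(\zeta(\gamma))$ lies in the centre of $L^{F'}$.

\begin{theo}\label{th-A}
Let $x$ be a point of type $w$. There is a $G^F$-equivariant isomorphism
\[
R\Gamma(\D_{x,1},\Lambda)\simeq R\Gamma(Y_w,\Lambda).
\]
In case \textup{(BT)}, and in case \textup{(Sh)} for Hodge type, each $\gamma\in I$ acts on the cohomology groups as $\lambda(\zeta(\gamma))$ does.
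\end{theo}

In particular, the alternating sum of the $H^i(\D_{x,1},\overline\Q_l)$ is the Lusztig induction of the regular representation of $L^{F'}$.

\begin{theo}\label{th-B}
Let $H$ be a $p$-divisible group over $k$, of type $w$ and $a$-number $a$. Let $h'$ be the height of its local-local part.
\begin{itemize}
\item[(i)] If $a\le1$, then $H^i(\D_{H,1},\Z_l)$ is free for all $i$.
\item[(ii)] If $a\ge3$, or more generally if $\ell(w)>h'$, then $H^3(\D_{H,m},\Z_l)$ contains $\Z_l/(p^2-1)$ for all $m\ge1$.
\end{itemize}
\end{theo}

The proof will show that the only case not covered is $a=2$, $\ell(w)=h'$.

Now let $\operatorname{Res}_{\F_q/\F_p}G_0$ be a simple factor of $\mathcal G^{\mathrm{ad}}_{\F_p}$, with $G_0$ absolutely simple. We call \emph{legs} the non-trivial components of $\mu$ on its geometric factors. We view them as dominant coweights of $G_0$. We say that the factor is \emph{small} if it has no leg, or if it is in the following list:
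\begin{itemize}
\item[(a)] one leg, equal to $\omega_1^\vee$ or $\omega_n^\vee$, with $G_0$ of type $A_n$ or ${}^2A_n$;
\item[(b)] one leg, equal to $\omega_1^\vee$, with $G_0$ the adjoint group of a quadratic form (this includes $\omega_2^\vee$ in types $A_3$, ${}^2A_3$ and $C_2$);
\item[(c)] two legs, equal to $\omega_1^\vee$ and $\omega_n^\vee$, with $G_0$ split of type $A_n$.
\end{itemize}
These are the unramified cases in the classification \cite{GHN} of fully Hodge--Newton decomposable data.

\begin{theo}\label{th-C}
Suppose that $\mathcal G$ has simply connected derived group. Suppose that it has a factor $\operatorname{Res}_{\F_q/\F_p}G_0$ which is not small, with $G_0$ not of type ${}^2A_2$ or ${}^2A_4$. Let $x$ be a point whose type is the longest element of $W^{\mu_0}$. Then $H^3(\D_{x,m},\Z_l)$ has non-zero torsion for every prime $l$ dividing $q^2-1$ and every $m\ge1$.
\end{theo}

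\begin{coro}\label{cor-D}
Let $p>2$, and let $x$ come from an abelian variety of $a$-number $a$.
\begin{itemize}
\item[(i)] On a Siegel variety, if $a\ge3$, then $H^3(\D_{x,m},\Z_l)$ contains $\Z_l/(p^2-1)$ for all $m\ge1$.
\item[(ii)] Consider a Hilbert modular variety for a field of degree $f$ in which $p$ is inert. If $a\le2$, the cohomology of $\D_{x,1}$ is free. If $a\ge3$, the torsion in $H^3$ of each connected component of $\D_{x,1}$ is $\Z_l/(p^{2f}-1)$.
\end{itemize}
\end{coro}

\section{Vanishing cycles at level $p$}

In this section $\Lambda=\Z/l^n$. All the maps are compatible with change of $n$, so the case of $\Z_l$ follows.

\subsection{Cohomology of large polydiscs}

The tameness argument in the next proof is Verdier's \cite{Ver}.

\begin{prop}\label{prop-disc}
Let $\Gm$ act on $E=\A^d_k$ with weights $m_1,\dots,m_d>0$, and let $\Lc$ be a constructible locally constant $\Lambda$-sheaf on $E$. Let $s\in C^\flat$ be a non-negative rational power of $p^\flat$. Let $\mathbb B_s$ be the polydisc $\{|t_i|\le|s|^{-m_i}\}$ over $C^\flat$. Then $R\Gamma(E,\Lc)\to R\Gamma(\mathbb B_s,\Lc)$ is an isomorphism.
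\end{prop}

\begin{proof}
For $s=1$, this follows from Huber's comparison theorem \cite[3.5.13]{Hub} and the local acyclicity of smooth morphisms.

Let $|s|<1$, so that $C^\flat$ is a completed algebraic closure of $k(\!(s)\!)$. Let $\Lc'$ be the pullback of $\Lc$ to $E\times\Gm$ by $(t,s)\mapsto s^{-1}\cdot t$. Let $R\Psi$ be its complex of nearby cycles along $s=0$. After rescaling, the same comparison theorem identifies our map with
\[
R\Gamma(E_{\bar\eta},\Lc')\longrightarrow R\Gamma(E,R\Psi).
\]

\emph{The monodromy is tame.} The sheaves $R^i\Psi$ are constructible \cite[Th.\ finitude]{SGA}. So inertia acts on their sum through a faithful action of some finite group $\operatorname{Gal}(K/k(\!(s)\!))$. For $b\in k^\times$, the automorphism $(t,s)\mapsto(b\cdot t,bs)$ preserves $\Lc'$. Hence every extension of $s\mapsto bs$ to the separable closure preserves $K$.

Suppose that $K$ is wildly ramified, and let $k(\!(\sigma)\!)$ be its maximal tame subextension, with $\sigma$ a root of $s$. Then $K$ contains an extension $y^p-y=f(\sigma)$, where $f$ has a pole of order prime to $p$. It therefore contains the extensions $y^p-y=f(b\sigma)$ for all $b\in k^\times$. There are infinitely many of these, a contradiction.

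\emph{Contraction.} For $\nu$ prime to $p$, let $\Lc'_\nu$ be the pullback of $\Lc'$ by $s=\sigma^\nu$. Let $\mathcal K_\nu$ be its derived direct image on $E\times\A^1$. By tameness, $R\Psi=\varinjlim_\nu\mathcal K_\nu|_{E\times0}$.

The complex $\mathcal K_\nu$ is equivariant for the action $b\cdot(t,\sigma)=(b^\nu\cdot t,b\sigma)$, whose weights are positive. By the contraction lemma \cite{Spr,Ver}, its cohomology on $E\times\A^1$ and its cohomology on $E\times0$ both map isomorphically to its stalk at the origin. Hence
\[
R\Gamma(E,\Lc)\otimes^{\mathbb L}R\Gamma(\Gm,\Lambda)=R\Gamma(E\times\Gm,\Lc'_\nu)\xrightarrow{\ \sim\ }R\Gamma(E\times0,\mathcal K_\nu).
\]
In the limit over $\nu$, the group $H^1(\Gm,\Lambda)$ dies, and the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{th-A}}\label{ss-proofA}

For rational $0<\rho\le1$, put
\[
D(\rho)=\{|t_\alpha|\le|p|^{\rho m_\alpha/e}\}\subset\D_{x,0}.
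\]
Since the $m_\alpha$ are positive, these polydiscs exhaust $\D_{x,0}$ as $\rho\to0$. Let $\widetilde D(\rho)$ be the perfectoid polydisc obtained by extracting all $p$-power roots of the $t_\alpha$. The group $\Delta=\Z_p(1)^{\dim U}$ acts on it. Let $\D(\rho)$ and $\widetilde\D(\rho)$ be the pullbacks of $\D_{x,1}$ to $D(\rho)$ and $\widetilde D(\rho)$.

\smallskip
\emph{Step 1: tilting.} Choose $s_0\in C^\flat$ with $s_0^e=z$. Suppose that $g'^{-1}F(g')=u(t')\dot w$. Then $g=g'\lambda(s_0)$ satisfies
\[
g^{-1}F(g)=\lambda(s_0)^{-1}\,u(t')\,(F'\lambda)(s_0)\,\dot w=\mu(z)\,u\big((s_0^{m_\alpha}t'_\alpha)_\alpha\big)\,\dot w .
\]
Put $t'_\alpha=s_0^{-m_\alpha}t_\alpha^\flat$. By \eqref{eq-lang}, the tilt of $\widetilde\D(\rho)$ is the pullback of the torsor $Z_w\to U$ to the perfection of the polydisc $\{|t'_\alpha|\le|s_0|^{-(1-\rho)m_\alpha}\}$.

Tilting and perfection do not change the \'etale topos \cite[7.12, 7.19]{Sch}. Apply Proposition \ref{prop-disc} to the direct image of $\Lambda$ under $Z_w\to U$. We obtain isomorphisms
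\begin{equation}\label{eq-tilt}
R\Gamma(Z_w,\Lambda)\xrightarrow{\ \sim\ }R\Gamma(\widetilde\D(\rho),\Lambda),
\end{equation}
compatible with restriction in $\rho$.

\smallskip
\emph{Step 2: descent.} Extracting $p^j$-th roots of the $t_\alpha$ gives a finite covering of $\D(\rho)$. A finite $p$-group quotient of $\Delta$ acts transitively on its geometric fibres. So the invariants in the direct image of $\Lambda$ are $\Lambda$. Passing to the limit over $j$ \cite[7.18]{Sch}, we get
\[
H^i(\D(\rho),\Lambda)=H^i(\widetilde\D(\rho),\Lambda)^\Delta .
\]
By \eqref{eq-tilt}, restriction from $\widetilde\D(\rho)$ to $\widetilde\D(1)$ is an isomorphism on cohomology, and it is $\Delta$-equivariant. So restriction from $\D(\rho)$ to $\D(1)$ is an isomorphism too. Therefore $R\Gamma(\D_{x,1},\Lambda)=R\Gamma(\D(1),\Lambda)$.

\smallskip
\emph{Step 3: $\Delta$ acts trivially.} Write $\widetilde\D(1)^\flat=\operatorname{Spa}(A,A^\circ)$. By Step 1, $A^\circ$ is the completion of $\mathcal O(Z_w^{\mathrm{perf}})\otimes_k\mathcal O_{C^\flat}$. Thus $A^\circ/A^{\circ\circ}=\mathcal O(Z_w^{\mathrm{perf}})$, and for $\rho=1$ the map \eqref{eq-tilt} is pullback by specialization. It is therefore equivariant for every continuous automorphism of $A$.

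An element $\delta\in\Delta$ multiplies each $t'_\alpha$ by an element of $1+\mathfrak m_{C^\flat}$. So it induces an automorphism of the finite \'etale covering $Z_w^{\mathrm{perf}}\to U^{\mathrm{perf}}$ over the identity of the base. The fibre of $\widetilde\D(1)$ over the origin is the fibre of $\D_{x,1}$ over the origin, on which $\delta$ acts trivially. This fibre specializes bijectively to the fibre of $Z_w$ over $1\in U$. As $U$ is connected, $\delta$ acts trivially on $Z_w^{\mathrm{perf}}$, and hence on $H^i(\widetilde\D(1),\Lambda)$.

With Lemma \ref{lem-ZY}, we have now obtained $G^F$-equivariant isomorphisms
\[
R\Gamma(\D_{x,1})\xrightarrow{\sim}R\Gamma(\D(1))\xrightarrow{\sim}R\Gamma(\widetilde\D(1))\xleftarrow{\sim}R\Gamma(Z_w)\xleftarrow{\sim}R\Gamma(Y_w).
\]

\smallskip
\emph{Step 4: inertia.} The element $\gamma(s_0)/s_0$ reduces to $\zeta(\gamma)$. So $\gamma$ induces an automorphism of $Z_w^{\mathrm{perf}}$ which lies over $t'_\alpha\mapsto\zeta(\gamma)^{m_\alpha}t'_\alpha$. By the computation of Step 1, so does right multiplication by $\lambda(\zeta(\gamma))$. As in Step 3, it suffices to compare these two actions of $I$ on the fibre over the origin.

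Let $I_\infty\subset I$ be the stabilizer of $p^\flat$. The description \eqref{eq-lang} of this fibre is $I_\infty$-equivariant, and its points are the $g'\lambda(s_0)$ with $g'\in G(k)$ in the fibre of $Z_w$. So the two actions agree on $I_\infty$.

Under our hypothesis, the fibre is a set of bases of the $p$-torsion of a $p$-divisible group over $\breve\Z_p$, or of its dual. By Fontaine's bound \cite[Th\'eor\`eme A]{Fon}, the upper ramification group $I^y$ acts trivially on it for $y>1/(p-1)$. The character $\zeta$ is tame, so it is also trivial on $I^y$. The first upper ramification break of $\breve\Q_p(p^{1/p^\infty})$ is $p/(p-1)$, so $I=I^yI_\infty$ for $y=p/(p-1)$. The two actions therefore agree on $I$. \qed

\section{A torsion class}

In \S\S\ref{ss-class}--\ref{ss-three}, $G$ is any semisimple simply connected group over $k$. It has a Frobenius endomorphism $F$ and an $F$-stable Borel subgroup $B=TN$. For a simple reflection $s$, let $G_s\simeq SL_2$ be the corresponding subgroup, and let $\dot s\in G_s$ be a lift. We fix $\xi\in H^3(G,\Z_l)$.

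\subsection{The class and its behaviour on subwords}\label{ss-class}

\begin{defi}
For a word $\s=s_1\cdots s_n$ in the simple reflections, put
\[
Z(\s)=\Big\{(g,h_1,\dots,h_n)\in G\times\prod_iN\dot s_iN:\ g^{-1}F(g)=h_1\cdots h_n\Big\}.
\]
Let $\tau=g^*\xi\in H^3(Z(\s),\Z_l)$, and let $o(\s)$ be its order.
\end{defi}

The variety $Z(\s)$ is a $G^F$-torsor over an affine space. The class $\tau$ is $G^F$-invariant because $G$ is connected. So $\tau$ is a torsion class.

\rem suppose that the letters of $\s$ lie in an $F$-stable set $J$, and let $G_J$ be generated by the $G_s$, $s\in J$. The variety attached to $G_J$ is contained in $Z(\s)$. So the order computed for $(G_J,\xi|_{G_J})$ divides $o(\s)$.

\begin{lemm}\label{lem-torus}
Over any algebraically closed extension of $k$, the pair $(Z(\s),\tau)$ is unchanged, up to isomorphism, when the $\dot s_i$ are multiplied by elements of $T$. The integer $o(\s)$ depends only on the image of $\s$ in the braid monoid.
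\end{lemm}

\begin{proof}
Moving the elements of $T$ to the left, we reduce to the equation $g^{-1}F(g)=t\,h_1\cdots h_n$. Let $w$ be the product of the $s_i$. By Lang's theorem, $t=t_0\cdot w(F(t_0))^{-1}$ for some $t_0\in T$. Put $b_n=F(t_0)$ and $b_{i-1}=s_i(b_i)$. Then
\[
(g,h_i)\mapsto(gt_0,\ b_{i-1}^{-1}h_ib_i)
\]
is an isomorphism onto $Z(\s)$, and right translations preserve $\xi$.

For a reduced expression of $y\in W$, multiplication $\prod N\dot s_iN\to N\dot yN$ is a bundle in affine spaces. So braid relations do not change $o(\s)$.
\end{proof}

The family used in the next proof is that of Bonnaf\'e and Rouquier \cite{BR2}.

\begin{prop}\label{prop-sub}
If $\s'$ is obtained from $\s$ by deleting letters, then $o(\s')$ divides $o(\s)$.
\end{prop}

\begin{proof}
It suffices to delete one letter $s=s_i$. Define $\mathcal Z$ like $Z(\s)$, but with $h_i$ ranging over the group $G_sN$. Let $\pi:\mathcal Z\to\A^1$ be the lower left entry of the image of $h_i$ in $G_s\simeq SL_2$. This morphism is smooth, because the Lang map is \'etale. The class $\tau=g^*\xi$ is defined on all of $\mathcal Z$.

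On the geometric generic fibre, $h_i$ ranges over $Nt\dot sN$ for some $t\in T$. So $\tau$ has order $o(\s)$ there, by Lemma \ref{lem-torus}. Local acyclicity of $\pi$ gives a map
\[
H^3(\mathcal Z_{\bar\eta},\Z_l)\longrightarrow H^3(\mathcal Z_0,R\Psi\Z_l)=H^3(\mathcal Z_0,\Z_l),
\]
compatible with the restrictions from $\mathcal Z$. Hence $o(\s)\tau$ vanishes on $\mathcal Z_0$. Finally, $\mathcal Z_0$ contains $Z(\s')$ as the locus $h_i=1$.
\end{proof}

\begin{lemm}\label{lem-res}
Suppose that $G=\prod_{j\in\Z/f}G_j$ with $F(G_j)=G_{j+1}$. Let $\s$ be a non-empty word, and let $\s_j$ be the subword of its letters belonging to $G_j$. Put
\[
\s^\sharp=\s_f\,F(\s_{f-1})\cdots F^{f-1}(\s_1),
\]
a word for $(G_0,F^f)$. There is a morphism $Z(\s)\to Z(\s^\sharp)$ over $g\mapsto g_0$ which induces an isomorphism on cohomology.
\end{lemm}

\begin{proof}
Let $y_j$ be the component of $h_1\cdots h_n$ in $G_j$. The defining equation reads $F(g_{j-1})=g_jy_j$ for all $j$. It determines the other $g_j$ from $g_0$, and reduces to
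\[
g_0^{-1}F^f(g_0)=y_f\,F(y_{f-1})\cdots F^{f-1}(y_1).
\]
So $Z(\s)$ is the pullback of $Z(\s^\sharp)$ along a map between the two base affine spaces. This map applies powers of $F$ and absorbs factors $N$ into adjacent cells. It is thus a composite of a universal homeomorphism and a bundle in affine spaces.
\end{proof}

\subsection{Three equal letters}\label{ss-three}

The first half of the next proof adapts Lusztig's computation \cite{Lus} of the quotient of a Coxeter variety by a unipotent group.

\begin{prop}\label{prop-sl2}
Let $G=SL_2$ over $\F_q$, let $\xi$ be a generator, and let $\s=s^n$. If $n\le2$, then $H^*(Z(\s),\Z_l)$ is free. If $n\ge3$, then $Z(\s)$ is connected, and the torsion in $H^3(Z(\s),\Z_l)$ is $\Z_l/(q^2-1)$, generated by $\tau$.
\end{prop}

\begin{proof}
We may assume $n\ge1$. Let $v_i$ be the first column of $gh_1\cdots h_i$. This makes $Z(\s)$ a bundle in affine spaces over
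\[
Y=\{(v_0,\dots,v_n)\in(\A^2)^{n+1}:\ \det(v_{i-1},v_i)=1,\ v_n=F(v_0)\},
\]
a smooth affine variety of dimension $n$. The class $\tau$ is $v_0^*\omega$, for a generator $\omega$ of $H^3(\A^2\setminus0,\Z_l)$. Put $\Gamma=SL_2(\F_q)$, $H^j=H^j(Y,\Z_l)$ and $v_i=(x_i,y_i)$. An element $b\in N^F=\F_q$ acts by $x_i\mapsto x_i+by_i$. Let $\psi$ be a non-trivial $\overline\F_l$-valued character of $N^F$.

\smallskip
\emph{The $\psi$-part of $H^j_c(Y,\overline\F_l)$ vanishes for $j\ne n$.} Stratify $Y$ according to which of the $y_i$ vanish. Consider a stratum on which $y_i=0$. Let $b\in\mathbb G_a$ act by $b$ on $v_0,\dots,v_i$ and by $b^q$ on $v_i,\dots,v_n$. This is consistent because $v_i$ is fixed, and it extends the action of $N^F$ to a connected group. So this stratum contributes nothing.

On the open stratum, put $\sigma=x_0/y_0$ and $\eta_i=1/(y_{i-1}y_i)$. Then $x_{i-1}/y_{i-1}-x_i/y_i=\eta_i$. So the stratum is the covering
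\[
\sigma-\sigma^q=\eta_1+\dots+\eta_n
\]
of the torus with coordinates $y_0,\dots,y_{n-1}$. The map $y\mapsto\eta$ is an isogeny of degree $q-(-1)^n$, which is prime to $p$. Hence the $\psi$-part is the compactly supported cohomology, on $\Gm^n$, of a successive extension of sheaves $\boxtimes_i(\mathcal K_i\otimes\Lc_\psi)$. Here the $\mathcal K_i$ are Kummer sheaves and $\Lc_\psi$ is an Artin--Schreier sheaf. Each factor has cohomology only in degree $1$, which proves the claim.

By Poincar\'e duality and universal coefficients, the complement of the $N^F$-invariants in $H^j$ is zero for $j\ne n$ and free for $j=n$. The conjugates of $N^F$ generate $\Gamma$. So $\Gamma$ acts trivially on $H^j$ for $j<n$, and on all the torsion. In particular $Y$ is connected.

\smallskip
\emph{The spectral sequence.} Since $Z(\s)/\Gamma$ is an affine space, the spectral sequence with terms $H^i(\Gamma,H^j)$ converges to $\Z_l$ placed in degree $0$. By \S\ref{app-groups}, $H^2(\Gamma,\Z_l)=H^3(\Gamma,\Z_l)=0$.

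For $n=1$, $Y$ is an affine curve and its cohomology is free. For $n\ge2$, the group $H^1=(H^1)^\Gamma$ injects into $H^2(\Gamma,\Z_l)$, so it is zero. Then $(H^2)^\Gamma$ injects into $H^3(\Gamma,\Z_l)$, so it is zero too. For $n=2$, this shows that $H^2$ is free.

For $n\ge3$, it shows that $H^2=0$. So the transgression
\[
d_4:(H^3)^\Gamma\longrightarrow H^4(\Gamma,\Z_l)
\]
is an isomorphism, and its source is the torsion of $H^3$. The map $v_0:Y\to\A^2\setminus0$ is equivariant. Hence $d_4\tau$ is, up to a unit, the Euler class of the standard representation. By \S\ref{app-groups}, this class generates $H^4(\Gamma,\Z_l)\simeq\Z_l/(q^2-1)$.
\end{proof}

Call an $F$-orbit of simple reflections \emph{commuting} if its elements commute with each other. In a simple group, the only orbit which is not commuting is the middle one in type ${}^2A_{2n}$.

\begin{prop}\label{prop-three}
Let $G$ be almost simple over $k$ and defined over $\F_q$, and let $\xi$ be a generator. Suppose that one of the following holds:
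\begin{itemize}
\item[(i)] at least three letters of $\s$ lie in the orbit of $s$, and this orbit is commuting;
\item[(ii)] $G$ is split, and $\s$ has a subword $stst$ with $st$ of order $3$.
\end{itemize}
Let $\kappa$ be the Dynkin index of $G_s$ in $G$. Then $o(\s)$ is a multiple of the order of $\kappa$ in $\Z_l/(q^2-1)$.
\end{prop}

\begin{proof}
We have $stst=ssts$ in the braid monoid. So (ii) reduces to (i), by Proposition \ref{prop-sub} and Lemma \ref{lem-torus}.

In case (i), let $J$ be the orbit and $f$ its cardinality. By Proposition \ref{prop-sub} and the remark in \S\ref{ss-class}, we may replace $\s$ by three of its letters lying in $J$, and $G$ by $G_J=\prod_{j\in\Z/f}SL_2$. The class $\xi$ restricts to $\kappa\sum_j\xi_j$, where the $\xi_j$ are generators satisfying $F^*\xi_j=q^2\xi_{j-1}$.

With the notation of the proof of Lemma \ref{lem-res}, we have $F(g_{j-1})=g_jy_j$, and $y_j$ factors through an affine space. Since $\xi_j$ is primitive, $g_j^*\xi_j=q^2g_{j-1}^*\xi_{j-1}$. Therefore
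\[
\tau=\kappa\,\frac{q^{2f}-1}{q^2-1}\ g_0^*\xi_0 .
\]
By Lemma \ref{lem-res} and Proposition \ref{prop-sl2}, the class $g_0^*\xi_0$ generates a copy of $\Z_l/(q^{2f}-1)$. The result follows.
\end{proof}

\subsection{Proof of the main theorems}

We return to the notation of Section 1.

\begin{lemm}\label{lem-summand}
Suppose that $G^{\mathrm{der}}$ is simply connected. Let $x$ have type $w$, and let $\mathbf w$ be a reduced word for $w$. Form $Z(\mathbf w)$ in $G^{\mathrm{der}}$. Then $H^i(Z(\mathbf w),\Z_l)$ is a direct summand of $H^i(\D_{x,m},\Z_l)$ for all $m\ge1$.
\end{lemm}

\begin{proof}
Let $Y(w)=\{gN:\ g^{-1}F(g)\in N\dot wN\}$. By Lemma \ref{lem-type}, $N=(N\cap L)V$ and $N\cap L$ is $F'$-stable. Lang's theorem for $N\cap L$ shows that $Y_w\to Y(w)$ is a torsor under the $p$-group $(N\cap L)^{F'}$.

By Lang's theorem for $T$, we may take $\dot w$ in $G^{\mathrm{der}}$. Then $Y(w)$ is a disjoint union of copies of the analogous variety for $G^{\mathrm{der}}$. Over the latter, $Z(\mathbf w)$ is an iterated bundle in affine spaces. So $H^i(Z(\mathbf w),\Z_l)$ is a direct summand of $H^i(Y_w,\Z_l)$. We conclude by Theorem \ref{th-A} and the remark in \S1.1.
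\end{proof}

\begin{proof}[Proof of Theorem \ref{th-B}]
The permutation $w$ is increasing on $[1,c]$ and on $[c+1,h]$. On the Dieudonn\'e module modulo $p$, Frobenius sends $e_i$ to a non-zero multiple of $e_{w(i)}$ for $i\le c$, and to $0$ for $i>c$. The $a$-number is the dimension of the intersection of its kernel and its image, so
\[
a=\#\{i\le c:\ w(i)>c\}.
\]
The \'etale and multiplicative parts correspond to the fixed points of $w$. Hence, in the Young diagram of $w$ (see \S\ref{app-min}), $a$ is the length of the main diagonal, and $h'$ is the number of rows plus the number of columns.

If the diagram is non-empty, $\ell(w)-(h'-1)$ is therefore the number of boxes outside the first row and the first column. This number is $0$ if $a=1$. It is at least $1$ if $a=2$, and at least $4$ if $a\ge3$.

(ii) If $\ell(w)>h'$, the diagram contains the box $(2,3)$ or the box $(3,2)$. The chain of boxes $(1,1),(1,2),(2,2),(2,3)$, or its transpose, gives a subword $stst$ of $\mathbf w$ with $st$ of order $3$. Apply Proposition \ref{prop-three}, with $\kappa=1$, and Lemma \ref{lem-summand}.

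(i) If $a=0$, then $w=1$ and $Y_w$ is finite. If $a=1$, the diagram is a hook. So $w$ is a Coxeter element of the middle block of a standard Levi subgroup $GL_{h_1}\times GL_{h'}\times GL_{h_2}$. Along the $h'$-cycle $w$, the values of $\mu$ pass exactly once from $0$ to $1$. Hence the sequences $(\mu_{w^j(i)})_j$, for $i$ in this cycle, are pairwise distinct and non-constant. Thus $L=GL_{h_1}\times\Gm^{h'}\times GL_{h_2}$.

By transitivity of Deligne--Lusztig varieties, $Y_w$ is then a disjoint union of copies of a Coxeter variety of $GL_{h'}$. The cohomology of the latter does not depend on the Coxeter element, because cyclic shifts induce universal homeomorphisms \cite[\S1]{DL}. By Theorem \ref{th-A}, it is the cohomology of the Lubin--Tate space of height $h'$ and level $p$. This is free by Boyer's theorem \cite{Boy}; see also \cite{BR1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-C}]
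We use Lemma \ref{lem-summand}. By Proposition \ref{prop-sub} and the remark in \S\ref{ss-class}, we may restrict to the given factor. By Lemma \ref{lem-res}, we may then work in the simply connected cover of $G_0$. The word $\s$ is a concatenation of words $\mathbf w_\nu$ of \S\ref{app-min}, one for each leg $\nu$.

In the types which occur, $\kappa$ is $1$ or $2$. If $q$ is odd, then $8$ divides $q^2-1$. So $\kappa$ is non-zero in $\Z_l/(q^2-1)$ whenever $l$ divides $q^2-1$. It remains to check that $\s$ satisfies (i) or (ii) of Proposition \ref{prop-three}. Every simple reflection occurs in every $\mathbf w_\nu$.

\emph{Three legs or more.} There is a commuting orbit, since the type is not ${}^2A_2$. So (i) holds.

\emph{Two legs.} Condition (i) holds if one leg has two letters in a commuting orbit. In type ${}^2A_n$ with $n\ge3$, the orbit $\{s_1,s_n\}$ will do. By the table in \S\ref{app-min}, the only other case left is $G_0$ split of type $A_n$, with both legs in $\{\omega_1^\vee,\omega_n^\vee\}$. As the factor is not small, the legs are equal and $n\ge2$. Then $\s$ is the square of a Coxeter word, and (ii) holds.

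\emph{One leg $\nu$.} As the factor is not small, we are in one of the following cases.
\begin{itemize}
\item Type $A_{n-1}$, with $\nu=\omega_j^\vee$, $2\le j\le n-2$ and $n\ge5$. If $G_0$ is split, the rectangle contains the box $(2,3)$ or $(3,2)$, and (ii) holds. Otherwise $n\ge6$, and four letters lie in the commuting orbit $\{s_2,s_{n-2}\}$.
\item Type $C_n$ with $n\ge3$, or type $D_n$ with $n\ge5$ and $\nu$ a spin coweight. The reflection $s_3$ is fixed by Frobenius and occurs three times.
\item Type $D_4$, with Frobenius moving the node of $\nu$. The orbit of this node is commuting and contains at least three letters.
\item Type $E_6$ or $E_7$. The reflection at the branch node is fixed by Frobenius and occurs at least four times. \qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-D}]
We compute $a$ in the standard representation, as in the proof of Theorem \ref{th-B}.

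(i) For $GSp_{2g}$, the integer $a$ is the number of sign changes of $w$. By \S\ref{app-min}, this is the number of occurrences of the long simple reflection in $\mathbf w$. Apply Proposition \ref{prop-three}, with $\kappa=1$, and Lemma \ref{lem-summand}.

(ii) Here $G^{\mathrm{der}}=\operatorname{Res}_{\F_{p^f}/\F_p}SL_2$, $L=T$ and $a=\ell(w)$. If $a=0$, then $Y_w$ is finite. Otherwise, by Lemma \ref{lem-res}, each component of $Y_w=Y(w)$ has the cohomology of $Z(s^a)$ for $SL_2$ over $\F_{p^f}$. The isomorphism of Theorem \ref{th-A} is composed of pullback maps, so it respects connected components. We conclude by Proposition \ref{prop-sl2}.
\end{proof}

\appendix

\section{Reminders on groups}

\subsection{Cohomology in low degree}\label{app-groups}

A split reductive group has the same $\Z_l$-cohomology over $k$ as over $\mathbb C$, cf.\ \cite[Sommes trig., \S8]{SGA}. If $G$ is semisimple and simply connected, then $H^1=H^2=0$. So every class in $H^3(G,\Z_l)$ is primitive.

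If moreover $G$ is almost simple and defined over $\F_q$, then $H^3(G,\Z_l)$ is free of rank one, and $F$ acts on it by $q^2$. A generator restricts on $G_s$ to $\kappa$ times a generator. The Dynkin index $\kappa$ is $1$ for a long root, and $2$ for a short root in types $B$ and $C$.

Let $\Gamma=SL_2(\F_q)$. It is generated by $p$-elements, so $H^2(\Gamma,\Z_l)=\operatorname{Hom}(\Gamma,\Q_l/\Z_l)=0$. A Sylow $l$-subgroup $P$ is cyclic or generalized quaternion, and its order is the $l$-part of $q^2-1$. By \cite[Ch.\ XII]{CE}, $H^3(P,\Z_l)=0$. Also, for $j\ge1$, the group $H^{4j}(P,\Z_l)$ is cyclic of order $|P|$, generated by the $j$-th power of a generator of $H^4$.

The group $P$ acts freely on $\A^2\setminus0$. By the Gysin sequence, multiplication by the Euler class is therefore bijective in large degrees. So this class generates $H^4(P,\Z_l)$. Restriction from $\Gamma$ to $P$ is injective. Hence $H^3(\Gamma,\Z_l)=0$, and the Euler class generates $H^4(\Gamma,\Z_l)\simeq\Z_l/(q^2-1)$.

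\subsection{Minuscule words}\label{app-min}

Let $w\in W^{\mu_0}$, and apply to $\mu_0$ the letters of a reduced word, from right to left. Each letter $s_i$ adds the simple coroot $\alpha_i^\vee$. So the number of occurrences of $s_i$ is the coefficient of $\alpha_i^\vee$ in $w\mu_0-\mu_0$.

Let $\nu$ be the dominant conjugate of $\mu_0$, and let $\mathbf w_\nu$ be a reduced word for the longest element of $W^{\mu_0}$. In Bourbaki's numbering, the multiplicities are as follows.
\[
\begin{array}{l|l}
\text{type and }\nu&\text{number of occurrences of }s_i\text{ in }\mathbf w_\nu\\ \hline
A_{n-1},\ \omega_j^\vee&\min(i,j,n-i,n-j)\\
B_n,\ \omega_1^\vee&2,\dots,2,1\\
C_n,\ \omega_n^\vee&1,2,\dots,n\\
D_n,\ \omega_1^\vee&2,\dots,2,1,1\\
D_n,\ \omega_{n-1}^\vee\text{ or }\omega_n^\vee&i\ \text{ for }i\le n-2\\
E_6,\ \omega_1^\vee\text{ or }\omega_6^\vee&2,2,3,4,3,2\\
E_7,\ \omega_7^\vee&2,3,4,6,5,4,3
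\end{array}
\]

For $GL_h$ and $\mu_0=(0^c,1^d)$, the Young diagram of $w\in W^{\mu_0}$ has rows of lengths $w(c)-c\ge\dots\ge w(1)-1$. List its boxes from right to left, in any order refining the product order, and write $s_{c+j-i}$ for the box $(i,j)$. This gives a reduced word for $w$.

\begin{thebibliography}{99}

\bibitem{ALB} J.~Ansch\"utz and A.-C.~Le~Bras. Prismatic Dieudonn\'e theory. \emph{Forum Math. Pi} 11, 2023.

\bibitem{Ber} V.~G.~Berkovich. Vanishing cycles for formal schemes II. \emph{Invent. Math.} 125, 1996.

\bibitem{BR1} C.~Bonnaf\'e and R.~Rouquier. Coxeter orbits and modular representations. \emph{Nagoya Math. J.} 183, 2006.

\bibitem{BR2} C.~Bonnaf\'e and R.~Rouquier. Compactification des vari\'et\'es de Deligne--Lusztig. \emph{Ann. Inst. Fourier} 59, 2009.

\bibitem{Boy} P.~Boyer. La cohomologie des espaces de Lubin--Tate est libre. \emph{Duke Math. J.} 172, 2023.

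\bibitem{CE} H.~Cartan and S.~Eilenberg. \emph{Homological algebra}. Princeton Univ. Press, 1956.

\bibitem{Dat} J.-F.~Dat. A lemma on nearby cycles and its application to the tame Lubin--Tate space. \emph{Math. Res. Lett.} 19, 2012.

\bibitem{SGA} P.~Deligne. \emph{Cohomologie \'etale (SGA $4\frac12$)}. Lecture Notes in Math. 569, 1977.

\bibitem{DL} P.~Deligne and G.~Lusztig. Representations of reductive groups over finite fields. \emph{Ann. of Math.} 103, 1976.

\bibitem{DLMS} H.~Du, T.~Liu, Y.~S.~Moon and K.~Shimizu. Completed prismatic $F$-crystals and crystalline $\Z_p$-local systems. \emph{Compos. Math.} 160, 2024.

\bibitem{Dud} O.~Dudas. Coxeter orbits and Brauer trees. \emph{Adv. Math.} 229, 2012.

\bibitem{Fon} J.-M.~Fontaine. Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$. \emph{Invent. Math.} 81, 1985.

\bibitem{GHN} U.~G\"ortz, X.~He and S.~Nie. Fully Hodge--Newton decomposable Shimura varieties. \emph{Peking Math. J.} 2, 2019.

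\bibitem{Hub} R.~Huber. \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}. Vieweg, 1996.

\bibitem{IKY} N.~Imai, H.~Kato and A.~Youcis. The prismatic realization functor for Shimura varieties of abelian type. arXiv:2310.08472.

\bibitem{Ito} K.~Ito. Deformation theory for prismatic $G$-displays. arXiv:2306.05361.

\bibitem{Lus} G.~Lusztig. Coxeter orbits and eigenspaces of Frobenius. \emph{Invent. Math.} 38, 1976.

\bibitem{MY} K.~Madapusi and A.~Youcis. On canonicity for integral models of Shimura varieties with hyperspecial level. arXiv:2604.06442.

\bibitem{PWZ} R.~Pink, T.~Wedhorn and P.~Ziegler. Algebraic zip data. \emph{Doc. Math.} 16, 2011.

\bibitem{Qui} D.~Quillen. On the cohomology and $K$-theory of the general linear groups over a finite field. \emph{Ann. of Math.} 96, 1972.

\bibitem{Sch} P.~Scholze. Perfectoid spaces. \emph{Publ. Math. IH\'ES} 116, 2012.

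\bibitem{Spr} T.~A.~Springer. A purity result for fixed point varieties in flag manifolds. \emph{J. Fac. Sci. Univ. Tokyo} 31, 1984.

\bibitem{Tak} Y.~Takaya. On depth-zero integral models of local Shimura varieties. arXiv:2505.10000.

\bibitem{Tak2} Y.~Takaya. Geometry around unramified CM points. arXiv:2609.24667.

\bibitem{Ver} J.-L.~Verdier. Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee. \emph{Ast\'erisque} 101--102, 1983.

\bibitem{Yos} T.~Yoshida. On non-abelian Lubin--Tate theory via vanishing cycles. \emph{Adv. Stud. Pure Math.} 58, 2010.

\end{thebibliography}

\end{document}
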